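\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\agr}{\mathrm{agr}}
\newcommand{\acc}{\mathrm{acc}}
\newcommand{\wdeg}{\mathrm{wdeg}}
\newcommand{\spn}{\mathrm{span}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cQ}{\mathcal{Q}}

\title{\bf Square-Root Soundness of the Lines Test over Prime Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The lines test checks whether a function on $F^m$ is close to a polynomial of total degree $d$ by comparing it, at a random point of a random line, with a univariate polynomial supplied for that line. Over a field of order $q$, the best known analysis applies when the test accepts with probability $\Omega((d/q)^{1/3})$. The exponent $1/3$ cannot be raised if all finite fields are to be covered.

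We show that over prime fields the right exponent is $1/2$. If the field has characteristic $p$ and the test accepts with probability $\epsilon$, then some polynomial of degree $d$ agrees with the function on at least a fraction $\epsilon-O(\sqrt{d/q+1/p})$ of the points. This holds for every degree and every number of variables, with an absolute constant. We also give examples over prime fields which show that no exponent larger than $1/2$ is possible.
\end{abstract}

\section{Introduction}

Throughout, $F$ is a finite field of order $q$ and characteristic $p$, and $d\ge1$ and $m\ge2$ are integers. A \emph{degree $d$ polynomial} is one of total degree at most $d$. For functions $f,g$ on a common domain, $\agr(f,g)$ is the fraction of points at which they are equal. For $f:F^m\to F$, we write $\agr_d(f)$ for the maximum of $\agr(f,g)$ over degree $d$ polynomials $g$.

\begin{definition}
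A \emph{lines table} $P$ assigns to each affine line $\ell\subset F^m$ a degree $d$ polynomial $P_\ell$ on $\ell$. Given $f$ and $P$, the \emph{lines test} chooses a line $\ell$ and a point $x\in\ell$ uniformly, and accepts if $P_\ell(x)=f(x)$. Its acceptance probability is denoted $\acc(f,P)$.
\end{definition}

Some table is always accepted with probability $\agr_d(f)$, namely the table of restrictions of a closest polynomial. The problem is to show that no table does much better.

The test is due to Rubinfeld and Sudan \cite{RS} and is a central part of the proof of the PCP theorem \cite{ALMSS}. Using a lemma of Polishchuk and Spielman \cite{PS}, Friedl and Sudan \cite{FS} showed that if the test rejects with probability $\delta\le1/8-\gamma$ and $q\ge c(\gamma)d$, then $\agr_d(f)\ge1-2\delta$.\footnote{They choose a line by a base point and an offset, which is zero with probability $q^{-m}$. The difference has no effect on the statements in this paper.} We will use the following weaker form of their theorem, which is reproved in \cite{HKSS}.

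\begin{theorem}[\cite{FS}]\label{thm:FS}
There is a constant $c_0$ such that if $q\ge c_0d$, $0<\delta<1/100$ and $\acc(f,P)\ge1-\delta$, then $\agr_d(f)\ge1-4\delta$.
\end{theorem}

Later work raised the admissible rejection probability from $1/8$ to nearly $1$. Raz and Safra \cite{RaS} did so for a test that uses planes. Arora and Sudan \cite{AS} did so for lines, when $q$ exceeds a fixed power of $d$. Harsha, Kumar, Saptharishi and Sudan \cite{HKSS} proved that $\agr_d(f)\ge\acc(f,P)-O((d/q)^{\tau})$ for a small constant $\tau>0$. Kominers, Thaler and Zheng \cite{KTZ} proved that $\agr_d(f)=\Omega(\acc(f,P))$ as soon as $\acc(f,P)\ge C(d/q)^{1/3}$. A revision of their report, joint with Dao \cite{DKTZ}, shows that $1/3$ is the best exponent for a statement about all finite fields. To our knowledge, no better exponent was known for prime fields.

\subsection{Improving the exponent}

Our main theorem shows that the cube root is a feature of small characteristic.

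\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that for all $F,m,d$, every function $f:F^m\to F$ and every lines table $P$,
\[
\agr_d(f)\ \ge\ \acc(f,P)-C\sqrt{\frac dq+\frac1p}.
\]
\end{theorem}

\noindent{\bf Remark.} If $q$ is prime, or more generally if $p\ge q/d$, the error term is $O(\sqrt{d/q})$. It is asymptotically smaller than $(d/q)^{1/3}$ whenever $q/d$ is large and $p\gg(q/d)^{2/3}$. For smaller characteristic we do not improve the threshold of \cite{KTZ}.

\medskip
The main work is in the case $m=2$. Each pair $(\ell,P_\ell)$ defines a curve in three-dimensional space. As in \cite{AS,HKSS,KTZ}, we look for a surface of low degree that contains most of these curves. Give the three variables weights $1,1,d$. A surface interpolated through the $q^2$ points of the graph of $f$ has weighted degree about $(dq^2)^{1/3}$. This must be less than the number of agreements on a line, which accounts for the cube root.

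We instead interpolate a polynomial whose degree is much \emph{larger} than $q$. It vanishes to high order on all $q^2$ vertical lines, and to a still higher order on the graph of $f$. In large characteristic, most of the curves then lie on factors that are repeated many times. For prime $q$, we show that the product of these factors, each taken once, has weighted degree only $O(\sqrt{dq})$.

This construction of the surface is the new step, and several of the tools around it are borrowed. Interpolation with multiplicities comes from Guruswami and Sudan \cite{GS}, and counting multiple zeros of a resultant from \cite{PS}. The step from the surface to polynomials, by lifting a simple root along the lines through a point, is that of \cite{HKSS}. To pass to general $m$ we decode from one advice point, following \cite{AS,STV,HKSS}, and arrange the argument so that only a constant factor is lost in the error term.

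\subsection{Optimality of the exponent}

\begin{theorem}\label{thm:lower}
Let $d=1$. For every sufficiently large prime $p$ and every $m\ge2$, there are a function $f:F_p^m\to F_p$ and a lines table $P$ with
\[
\acc(f,P)=\Omega(p^{-1/2})\qquad\text{and}\qquad \agr_1(f)=O(p^{-11/20}).
\]
The implied constants are absolute.
\end{theorem}

Consider the assertion that $\acc(f,P)\ge C(d/q)^\tau$ implies $\agr_d(f)=\Omega(\acc(f,P))$, for all $d$ and all prime $q$. By Theorems~\ref{thm:main} and~\ref{thm:lower}, the largest $\tau$ for which it holds is exactly $1/2$.

For $d=1$ and $m=2$ the question concerns incidences between points and lines in $F^3$, and our example is a projective variant of the integer grid examples of Guth and Katz \cite{GK}. Interpolation with high orders of vanishing has recently led to strong incidence bounds in positive characteristic \cite{Lew,PSTX}. We do not use those bounds.

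\subsection{An application}

Suppose a verifier wants the best acceptance probability of the lines test to be within $\epsilon$ of $\agr_d(f)$. By Theorem~\ref{thm:main}, a prime field of order $O(d/\epsilon^2)$ suffices, whereas a cube-root bound requires order $d/\epsilon^3$. The table of $f$ has $q^m$ entries, so for fixed $d$ and $m$ the dependence of its length on $\epsilon$ falls from $\epsilon^{-3m}$ to $\epsilon^{-2m}$.

\section{Soundness of the Lines Test}

In this section we prove Theorem~\ref{thm:main}. Put
\[
\sigma=\sqrt{d/q+1/p},
\]
so that $1/q\le d/q\le\sigma^2$. Given $f$ and $P$, let $\alpha_\ell=\agr(f|_\ell,P_\ell)$. Thus $\acc(f,P)=\E_\ell[\alpha_\ell]$. We write $t_+=\max(t,0)$. Two standard facts will be needed.

\begin{fact}\label{fact:sample}
Let a finite set carry a family of blocks of size $n\ge2$, such that any two elements lie in exactly one block. Let $\phi$ be a function from the set to $[0,1]$ with mean $\mu$. Then the average of $\phi$ over a random block has mean $\mu$ and variance at most $\mu/n$.
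\end{fact}

Indeed, two distinct random elements of a random block form a uniform pair of distinct elements, so their values have covariance at most $0$. We apply this to the points and lines of a plane ($n=q$). We also apply it to the lines through a fixed point, with the planes through that point as blocks ($n=q+1$).

For a subset $S$ of a plane, let $\mu(S)$ be its density in the plane and $\mu_\ell(S)$ its density on a line $\ell$. Bounding a maximum by the square root of a sum of squares, we get
\begin{equation}\label{eq:max}
\E_\ell\Big[\max_i\,\big(\mu_\ell(S_i)-\mu(S_i)\big)_+\Big]\le\Big(\frac1q\sum_i\mu(S_i)\Big)^{1/2}.
\end{equation}

\begin{fact}\label{fact:list}
If $Q_1,\dots,Q_r$ are distinct degree $d$ polynomials on a line or on a plane, then for every function $f$ on it, $\sum_i\agr(f,Q_i)\le1+r^2\sigma^2/2$.
\end{fact}

This is inclusion--exclusion, since any two of the polynomials agree on at most a fraction $d/q$ of the points.

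Our main lemma says that in a plane, a short list of polynomials accounts for nearly all of the acceptance probability.

\begin{lemma}[Main Lemma]\label{lem:main}
For every $f:F^2\to F$ and every lines table $P$, there is a set $\cQ$ of at most $8/\sigma$ bivariate degree $d$ polynomials such that
\[
\Pr_{\ell,\,x\in\ell}\big[P_\ell(x)=f(x)\text{ and }P_\ell\ne Q|_\ell\text{ for all }Q\in\cQ\big]\le150\sigma .
\]
\end{lemma}

The lemma is proved in Section~\ref{sec:mainlemma}. We first derive the theorem from it.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $K=\max(10^6,c_0)$, $C=2K$ and $\beta=1/500$. We may assume $\acc(f,P)\ge2K\sigma$, since otherwise there is nothing to prove. In particular $\sigma\le1/(2K)$ and $q\ge c_0d$. Put
\[
\tau=\acc(f,P)-K\sigma\ \ge\ K\sigma .
\]

Call a degree $d$ polynomial on a line $\ell$ a \emph{candidate} if its agreement with $f|_\ell$ is at least $\tau/2$. Each line has fewer than $4/\tau$ candidates. Otherwise Fact~\ref{fact:list}, applied to $\lceil4/\tau\rceil\le5/\tau$ of them, would give $2\le1+25\sigma^2/(2\tau^2)$, which is false.

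For each point $x$ we define a function $g_x:F^m\to F$ on the lines through $x$. If exactly one candidate on $\ell$ takes the value $f(x)$ at $x$, then $g_x|_\ell$ is that candidate. Otherwise $g_x|_\ell$ is the constant $f(x)$.

A plane $\pi\ni x$ is \emph{good for $x$} if there is a degree $d$ polynomial $Q$ on $\pi$ such that
\begin{itemize}
\item $\agr(f|_\pi,Q)>\tau$, and
\item $g_x|_\ell=Q|_\ell$ for all but at most a fraction $\beta$ of the lines $\ell$ with $x\in\ell\subset\pi$.
\end{itemize}
Otherwise $\pi$ is \emph{bad for $x$}.

For $x\in\ell$, let $\phi(x,\ell)=(\alpha_\ell-\tau)_+/\alpha_\ell$ if $P_\ell(x)=f(x)$, and let $\phi(x,\ell)=0$ otherwise. Then $0\le\phi\le1$, and
\begin{equation}\label{eq:phi}
\E_{\ell,\,x\in\ell}[\phi(x,\ell)]=\E_\ell[(\alpha_\ell-\tau)_+]\ge K\sigma .
\end{equation}

\begin{claim}\label{cl:plane}
For every plane $\pi$, we have
$\E_{\ell\subset\pi,\,x\in\ell}\big[\phi(x,\ell)\,\mathbf 1(\pi\text{ is bad for }x)\big]\le1200\sigma$.
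\end{claim}

Apply Lemma~\ref{lem:main} in $\pi$. For $Q\in\cQ$ let $S_Q=\{x\in\pi:Q(x)=f(x)\}$. Fact~\ref{fact:list} gives $\sum_Q\mu(S_Q)\le33$. So the right side of (\ref{eq:max}) is at most $6\sigma$ for the sets $S_Q$, and for any subsets of them. We divide the lines of $\pi$ into three classes.

The lines on which $P_\ell$ is not the restriction of any member of $\cQ$ contribute at most $150\sigma$.

Next consider the lines with $P_\ell=Q|_\ell$ for some $Q\in\cQ$ with $\mu(S_Q)\le\tau$. On such a line the mean of $\phi$ is $(\alpha_\ell-\tau)_+\le(\mu_\ell(S_Q)-\mu(S_Q))_+$. By (\ref{eq:max}) these lines contribute at most $6\sigma$.

On each remaining line, $P_\ell=Q|_\ell$ for some $Q\in\cQ$ with $\mu(S_Q)>\tau$. Fix such a $Q$, and let $T_Q$ be the set of $x\in S_Q$ for which $\pi$ is bad. To bound $\mu(T_Q)$, choose a random line $\ell'\subset\pi$ and a random $x\in\ell'$. The event that $x\in S_Q$ and $g_x|_{\ell'}\ne Q|_{\ell'}$ can occur in two ways.
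\begin{itemize}
\item $Q|_{\ell'}$ is not a candidate. By Fact~\ref{fact:sample} and Chebyshev's inequality, this holds for at most a fraction $4/(q\tau)$ of the lines, and on each of them $\mu_{\ell'}(S_Q)<\tau/2$. The probability is at most $2/q\le\sigma$.
\item $Q|_{\ell'}$ is a candidate, and another candidate agrees with it at $x$. The probability is at most $(4/\tau)(d/q)\le\sigma$.
\end{itemize}
For $x\in T_Q$ the event occurs for more than a fraction $\beta$ of the lines $\ell'\ni x$. Hence $\mu(T_Q)\le2\sigma/\beta=1000\sigma$. A line with $P_\ell=Q|_\ell$ contributes at most $\mu_\ell(T_Q)$, so by (\ref{eq:max}) the third class contributes at most $1006\sigma$. This proves Claim~\ref{cl:plane}.

\begin{claim}\label{cl:point}
There is a point $x$ for which at most a fraction $\beta$ of the planes through $x$ are bad.
\end{claim}

Let $\phi(x)$ be the average of $\phi(x,\ell)$ over all lines through $x$, and let $\phi(x,\pi)$ be the average over those that lie in $\pi$. Fact~\ref{fact:sample} gives $\E_{\pi\ni x}|\phi(x,\pi)-\phi(x)|\le q^{-1/2}\le\sigma$. If the claim failed, then every $x$ would satisfy
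\[
\E_{\pi\ni x}\big[\phi(x,\pi)\,\mathbf 1(\pi\text{ is bad for }x)\big]\ge\beta\phi(x)-\sigma .
\]
Averaging over $x$, and using (\ref{eq:phi}) and Claim~\ref{cl:plane}, we would get $1200\sigma\ge(\beta K-1)\sigma\ge1999\sigma$. This proves Claim~\ref{cl:point}.

\medskip
Fix such a point $x$ and put $g=g_x$. For each good plane $\pi$ fix a polynomial $Q_\pi$ as in the definition. It differs from $g$ on at most a fraction $\beta$ of $\pi\setminus\{x\}$.

We build a lines table for $g$. A line through $x$ receives $g|_\ell$, which has degree at most $d$. Any other line spans a plane $\pi$ with $x$. It receives $Q_\pi|_\ell$ if $\pi$ is good, and $0$ otherwise. Given that the tested line misses $x$, the plane $\pi$ is uniform among the planes through $x$, and the tested point is uniform in $\pi\setminus\{x\}$. So the test rejects with probability at most $2\beta$. By Theorem~\ref{thm:FS}, there is a degree $d$ polynomial $G$ with $\agr(g,G)\ge1-8\beta$.

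Thus $g$ and $G$ differ on at most a fraction $0.02$ of $F^m\setminus\{x\}$. By Markov's inequality, for at least $3/4$ of the planes $\pi\ni x$ they differ on at most a fraction $0.08$ of $\pi\setminus\{x\}$. If such a plane is good, then $G|_\pi$ and $Q_\pi$ agree on more than a fraction $d/q$ of it, so they are equal. Therefore $\agr(f|_\pi,G|_\pi)>\tau$ for at least half of the planes through $x$.

Finally, for $\ell\ni x$ let $\psi(\ell)$ be the agreement of $f$ and $G$ on $\ell\setminus\{x\}$. Its mean $\mu$ is their agreement on $F^m\setminus\{x\}$. On at least half of the planes through $x$, the average of $\psi$ is at least $\tau-q^{-2}$. By Fact~\ref{fact:sample} and Chebyshev's inequality, this average is at least $\mu+2\sigma$ on at most a quarter of them. Hence $\mu\ge\tau-3\sigma$, and
\[
\agr(f,G)\ge\tau-4\sigma\ge\acc(f,P)-C\sigma. \qedhere
\]
\end{proof}

\subsection{Proof of the Main Lemma}\label{sec:mainlemma}

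If $\sigma>1/60$ the empty list will do, so assume $\sigma\le1/60$. Set
\[
a=\Big\lfloor\frac1{30\sigma}\Big\rfloor,\qquad k=4a,\qquad R=900a^2 .
\]
Then $a\ge2$ and $1/(45\sigma)\le a\le1/(30\sigma)$. Since $R\sigma^2\le1$, we have
\[
Rd\le q\qquad\text{and}\qquad R<p .
\]

We work in $F[X,Y,Z]$. Let $\wdeg$ denote the degree when $X,Y,Z$ have weights $1,1,d$. It is additive on products. For $x=(x_1,x_2)\in F^2$ define the ideals
\[
I_x=(X-x_1,\ Y-x_2),\qquad J_x=(X-x_1,\ Y-x_2,\ Z-f(x)).
\]
These belong to the vertical line over $x$ and to the point $(x,f(x))$, respectively.

\begin{lemma}\label{lem:interp}
There is a nonzero polynomial $H$, of degree at most $R$ in $Z$ and total degree at most $(a+1)q$ in $X,Y$, such that $H\in I_x^{a}\cap J_x^{a+3k}$ for every $x\in F^2$. In particular $\wdeg H\le(a+2)q$.
\end{lemma}

\begin{proof}
There are more than $(R+1)(a+1)^2q^2/2$ unknown coefficients. The requirement at $x$ is that, for $0\le h\le R$, the coefficient of $(Z-f(x))^h$ vanish at $x$ to order at least $a+(3k-h)_+$. The number of homogeneous linear conditions that this imposes is
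\[
(R+1)\binom{a+1}2+\sum_{i=1}^{12a}\Big(ia+\binom{i+1}2\Big).
\]
The sum equals $6a(12a+1)(5a+\frac23)\le432a^2(a+1)$, which is less than $(R+1)(a+1)/2$. So there are fewer than $(R+1)(a+1)^2/2$ conditions at each of the $q^2$ points, and a nonzero solution exists.
\end{proof}

We next measure how strongly $H$ vanishes along the curves given by the table. For a line $\ell$, choose affine coordinates $T,U$ on the plane in which $\ell$ is $U=0$, and put $V=Z-P_\ell(T)$. Any polynomial $G$, over $F$ or over its algebraic closure $\overline F$, has a unique expansion
\[
G=\sum_{i,j}c_{ij}(T)\,U^iV^j .
\]
Since $\deg P_\ell\le d$, each $c_{ij}$ has degree at most $\wdeg G$. We say that $G$ \emph{contains the curve of $\ell$} if $c_{00}$ is the zero polynomial. When $\alpha_\ell>0$ we define
\[
v_\ell(G)=\min\{\,i+\alpha_\ell\,j:\ c_{ij}\ne0\,\},\qquad v_\ell(0)=\infty .
\]
This is a valuation, so it is additive on products. It is nonnegative, and it is positive exactly when $G$ contains the curve of $\ell$. Differentiation in $Z$ lowers it by at most $\alpha_\ell$.

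\begin{lemma}\label{lem:order}
If $\alpha_\ell>0$, then $v_\ell(H)\ge3k\alpha_\ell-2$.
\end{lemma}

\begin{proof}
Let $c_{ij}$ be a nonzero coefficient in the expansion of $H$. Let $x$ be the point of $\ell$ with $T=t$. Since $I_x=(T-t,U)$, the polynomial $c_{ij}$ vanishes at $t$ to order at least $a-i$. If $P_\ell(x)=f(x)$, then $J_x=(T-t,U,V)$, and the order is at least $a+3k-i-j$. Summing over $t\in F$ gives
\[
(a+2)q\ \ge\ \deg c_{ij}\ \ge\ q(a-i)+\alpha_\ell\,q\,(3k-j).
\]
Hence $i+\alpha_\ell j\ge3k\alpha_\ell-2$.
\end{proof}

Now factor $H$ over $F$ as
\[
H=B\cdot A_1^{e_1}\cdots A_r^{e_r}.
\]
Here the $A_i$ are the distinct irreducible factors that involve $Z$ and have multiplicity $e_i\ge k$, and $B$ collects all the other factors. Let
\[
A=A_1\cdots A_r\qquad\text{and}\qquad W=\wdeg A ,
\]
where $A=1$ if $r=0$. Because $R<p$, every irreducible factor of $H$ that involves $Z$ is separable as a polynomial in $Z$ over $F(X,Y)$.

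The next two lemmas show that $A$ contains nearly all the relevant curves and has small degree.

\begin{lemma}\label{lem:off}
$\E_\ell\big[\alpha_\ell\,\mathbf 1(A\text{ does not contain the curve of }\ell)\big]\le35\sigma$.
\end{lemma}

\begin{proof}
The lines with $\alpha_\ell<2/k$ contribute at most $2/k\le23\sigma$. Let $\mathcal L$ be the set of lines with $\alpha_\ell\ge2/k$ whose curve is not contained in $A$. For $\ell\in\mathcal L$, Lemma~\ref{lem:order} gives
\[
v_\ell(B)=v_\ell(H)\ge2k\alpha_\ell .
\]

View $B$ as a polynomial in $Z$ over $\overline F(X,Y)$, of degree $b\le R$. By separability, each of its roots has multiplicity less than $k$. As $k<p$, none of them is a root of all of $B,\partial_ZB,\dots,\partial_Z^{k-1}B$. Since $\overline F$ is infinite, some $\overline F$-linear combination $B'$ of these polynomials vanishes at no root of $B$. For every $\ell\in\mathcal L$, both $v_\ell(B)$ and $v_\ell(B')$ are at least $k\alpha_\ell$.

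Form the square matrix of order $R+b$ whose columns are the coefficient vectors, in the basis $1,Z,\dots,Z^{R+b-1}$, of
\[
Z^iB\quad(0\le i<R)\qquad\text{and}\qquad Z^iB'\quad(0\le i<b).
\]
The columns are independent over $\overline F(X,Y)$. Indeed, if $G_1B+G_2B'=0$ with $\deg_ZG_2<b$, then $B$ divides $G_2$ by coprimality, so $G_2=G_1=0$. Thus the determinant $\Delta$ is a nonzero element of $\overline F[X,Y]$, and its degree is at most $2R(a+1)q$.

Fix $\ell\in\mathcal L$ and change to the basis $1,V,\dots,V^{R+b-1}$. This change is unitriangular, so it preserves $\Delta$. Every column represents a polynomial of valuation at least $k\alpha_\ell$. So for $j<k$, every entry in the row of $V^j$ is divisible by $U^{\lceil\alpha_\ell(k-j)\rceil}$. Consequently the equation of $\ell$ divides $\Delta$ with multiplicity at least
\[
\sum_{j=0}^{k-1}\alpha_\ell(k-j)\ge\alpha_\ell k^2/2 .
\]
Summing over $\mathcal L$, we obtain
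\[
\sum_{\ell\in\mathcal L}\alpha_\ell\le\frac{4R(a+1)q}{k^2}=225(a+1)q .
\]
The plane has $q(q+1)$ lines, so $\mathcal L$ contributes at most $225(a+1)\sigma^2\le12\sigma$.
\end{proof}

\begin{lemma}\label{lem:degree}
$\deg_ZA\le225a$ and $W\le q/a$.
\end{lemma}

\begin{proof}
Write $H=A^kA^*$. Comparing degrees gives $\deg_ZA\le R/k=225a$, together with the preliminary bound
\[
W\le(a+2)q/k\le q/2 .
\]
To improve this bound we use the vanishing on vertical lines. For $G\ne0$ let $n_x(G)$ be the largest $n$ with $G\in I_x^n$. Equivalently, it is the least multiplicity at $x$ of a coefficient of $G$, viewed as a polynomial in $Z$. It is additive on products.

A nonzero bivariate polynomial of degree $D$ has at most $Dq$ zeros in $F^2$, counted with multiplicity \cite{DKSS}. Applying this to a nonzero coefficient of $A^*$ gives
\[
\sum_{x\in F^2}n_x(A^*)\le q\,\big((a+2)q-kW\big).
\]

Every irreducible factor of $A$ involves $Z$, so the coefficients of $A$ have no common factor. Hence two $\overline F$-linear combinations of them are coprime. Both have degree at most $W$, and multiplicity at least $n_x(A)$ at each $x$. B\'ezout's theorem gives
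\[
\sum_{x\in F^2}n_x(A)\le\sum_{x\in F^2}n_x(A)^2\le W^2 .
\]

Since $n_x(H)\ge a$ for every $x$, we conclude that
\[
aq^2\le kW^2+q\,\big((a+2)q-kW\big),
\]
that is, $kW(q-W)\le2q^2$. As $W\le q/2$, this gives $W\le4q/k=q/a$.
\end{proof}

It remains to extract polynomials from $A$. The third case below is the lifting argument of \cite{HKSS}.

\begin{proof}[Proof of Lemma~\ref{lem:main}]
Let $\cQ$ be the set of degree $d$ polynomials $Q(X,Y)$ for which $Z-Q$ divides $A$. Then $|\cQ|\le225a\le8/\sigma$. Write
\[
A=A^\circ\prod_{Q\in\cQ}(Z-Q).
\]
Since $A$ is squarefree, $A^\circ$ has no factor $Z-Q$ with $\deg Q\le d$.

Suppose $P_\ell$ is not the restriction of a member of $\cQ$. Then either $A$ does not contain the curve of $\ell$, or $A^\circ$ contains it. By Lemma~\ref{lem:off}, lines of the first kind contribute at most $35\sigma$ to the probability in question. We may assume that $A^\circ$ is not constant, as otherwise we are done. Let $A'=\partial_ZA^\circ$. Among the accepted pairs $(x,\ell)$ for which $A^\circ$ contains the curve of $\ell$, we distinguish three cases.

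\medskip\noindent{\bf Case 1: $A'$ also contains the curve of $\ell$.}
The resultant of $A^\circ$ and $A'$ with respect to $Z$ is nonzero, because $A^\circ$ is squarefree with separable factors. By Lemma~\ref{lem:degree} its degree is at most $450aW\le450q$. It lies in the ideal generated by $A^\circ$ and $A'$, so it is divisible by the equation of $\ell$. There are thus at most $450q$ such lines, and they contribute at most $450/q\le8\sigma$.

\medskip\noindent{\bf Case 2: $A'$ does not contain the curve of $\ell$, but $A'(x,f(x))=0$.}
Then $x$ is a zero of the restriction of $A'$ to the curve. This restriction is a nonzero univariate polynomial of degree at most $W$. Such pairs contribute at most $W/q\le45\sigma$.

\medskip\noindent{\bf Case 3: $A'(x,f(x))\ne0$.}
Fix a point $x$ that occurs in such a pair. Then $f(x)$ is a simple root of $A^\circ(x,Z)$. By Hensel's lemma there is a power series $\Phi\in F[[X-x_1,Y-x_2]]$, with constant term $f(x)$, such that $A^\circ(X,Y,\Phi)=0$. Let $Q$ be the sum of its terms of degree at most $d$.

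Let $(x,\ell)$ be any pair in this case. Both $\Phi|_\ell$ and $P_\ell$ are power series roots of $A^\circ$ along $\ell$, with the same simple root as constant term. By uniqueness in Hensel's lemma they are equal. Since $\deg P_\ell\le d$, it follows that $Q|_\ell=P_\ell$. So the equation of $\ell$ divides $A^\circ(X,Y,Q)$.

The polynomial $A^\circ(X,Y,Q)$ has degree at most $W$, and it is nonzero because $Z-Q$ does not divide $A^\circ$. Hence at most $W$ of the $q+1$ lines through $x$ occur. Such pairs contribute at most $W/(q+1)\le45\sigma$.

\medskip
The total is at most $(35+8+45+45)\sigma\le150\sigma$.
\end{proof}

\section{A Lower Bound over Prime Fields}

In this section we prove Theorem~\ref{thm:lower}, and $F=F_p$. We take the points of projective $3$-space that have small integer coordinates and project them to the plane from a random center. The function $f$ records the coordinate lost in the projection. We use one fact from the geometry of numbers.

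\begin{fact}\label{fact:lattice}
Let $\Lambda$ be a lattice of rank $r\le4$ and determinant $D$. If its vectors of length at most $L$ span a space of dimension $r$, then there are $O(L^r/D)$ of them.
\end{fact}

Indeed, every point of the span is within distance $rL/2$ of $\Lambda$, so the Voronoi cells of these vectors lie in a ball of radius $3L$. Recall also that the integer vectors orthogonal to a primitive integer vector $\nu$ form a lattice of determinant $|\nu|$.

Let $M=\lfloor p^{1/4}\rfloor$ and $\Gamma=\{1,\dots,M\}^4$. Let $S$ be the set of vectors in $\{1,\dots,2M^2\}^4$ that are not orthogonal, over $\Z$, to any nonzero integer vector of length at most $p^{1/20}$. Then $|S|\le16p^2$. We regard $\Gamma$ and $S$ also as subsets of $F^4$.

\begin{lemma}\label{lem:hyper}
Every linear hyperplane of $F^4$ contains $O(p^{29/20})$ vectors of $S$.
\end{lemma}

\begin{proof}
Consider the real span of these vectors. If it has dimension $4$, apply Fact~\ref{fact:lattice} to the preimage of the hyperplane in $\Z^4$, which has determinant $p$. There are then $O(M^8/p)=O(p)$ vectors. If it has dimension $3$, its primitive normal is longer than $p^{1/20}$ by the definition of $S$, and Fact~\ref{fact:lattice} gives $O(M^6/p^{1/20})$. If it has dimension at most $2$, two coordinates determine the others, and there are $O(M^4)=O(p)$ vectors.
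\end{proof}

\begin{lemma}\label{lem:triples}
There are $O(M^8)$ triples $(v,w,v')\in\Gamma^3$ of rank exactly $2$ over $F$.
\end{lemma}

\begin{proof}
The minors of order at most $3$ of the matrix with rows $v,w,v'$ have absolute value at most $6M^3<p$. So the matrix also has rank $2$ over the rationals. Its four columns span the plane orthogonal to some primitive $\nu\in\Z^3$. By Fact~\ref{fact:lattice}, each $\nu$ accounts for $O((M^2/|\nu|)^4)$ triples. The sum of $|\nu|^{-4}$ over nonzero $\nu\in\Z^3$ converges.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
First let $m=2$. Choose a uniformly random basis $\lambda_0,\dots,\lambda_3$ of the linear forms on $F^4$. The common kernel of $\lambda_0,\lambda_1,\lambda_2$ is a uniformly random one-dimensional subspace; let $c$ span it. For $u\in F^4$ with $\lambda_0(u)\ne0$, put
\[
\Pi(u)=\Big(\frac{\lambda_1(u)}{\lambda_0(u)},\frac{\lambda_2(u)}{\lambda_0(u)}\Big),\qquad h(u)=\frac{\lambda_3(u)}{\lambda_0(u)} .
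\]

\emph{The function.} For $x\in F^2$, let $n(x)$ be the number of distinct values $h(u)$ with $u\in S$ and $\Pi(u)=x$. If $n(x)>0$, choose $f(x)$ uniformly among these values. Otherwise put $f(x)=x_1^2$.

An affine function agrees with $x_1^2$ at no more than $2p$ points. Each of its other agreements with $f$ comes from a different vector of $S$, and all these vectors lie in one hyperplane. By Lemma~\ref{lem:hyper}, $\agr_1(f)=O(p^{-11/20})$ for every outcome of the random choices.

\emph{The table.} Call a pair $(v,w)\in\Gamma^2$ \emph{usable} if $v,w,c$ are independent over $F$ and $\lambda_0(v)\ne0$. In that case $(\lambda_0,\lambda_1,\lambda_2)$ is injective on $\spn(v,w)$. So $\Pi$ maps this span, where defined, onto a line $\ell(v,w)$ of $F^2$. On the span we have $h=P_{v,w}\circ\Pi$ for a degree $1$ polynomial $P_{v,w}$ on that line.

The line $\ell=\ell(v,w)$ determines the hyperplane $\spn(v,w,c)$. Let $N(\ell)$ be the number of vectors of $\Gamma$ in this hyperplane. At most $N(\ell)^2$ usable pairs give the line $\ell$. Choose one of them uniformly, independently of $f$, and put $P_\ell=P_{v,w}$. Lines that arise from no usable pair receive $0$.

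\emph{The acceptance probability.} Consider the tuples $(v,w,i,j)$ with $v,w\in\Gamma$ and with $i,j\in\{1,\dots,M\}$ coprime. There are $\Omega(M^{10})=\Omega(p^{5/2})$ of them. Write $u=iv+jw$. Call the tuple \emph{valid} if $(v,w)$ is usable, $u\in S$ and $\lambda_0(u)\ne0$.

Since $M^2<p$, different pairs $(i,j)$ have different ratios in $F$. So for fixed $(v,w)$, the valid tuples give different points $\Pi(u)$ of $\ell(v,w)$. Given the forms $\lambda_i$, the expected number of accepted pairs $(x,\ell)$ is therefore at least
\begin{equation}\label{eq:count}
\sum_{\text{valid tuples}}\frac1{N(\ell(v,w))^2\;n(\Pi(u))}.
\end{equation}

Now choose both the tuple and the forms at random. We make three estimates.
\begin{itemize}
\item The tuple is valid with probability $1-o(1)$. A fixed nonzero integer vector is orthogonal to $u$ with probability at most $1/M$, so $u\notin S$ with probability $O(p^{1/5}/M)=o(1)$. The vectors $v,w$ are dependent with probability $o(1)$. The remaining requirements fail with probability $O(1/p)$.

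\item $\E[n(\Pi(u))\,\mathbf 1(\text{valid})]=O(1)$. Any value other than $h(u)$ comes from some $u'\in S$ that is independent of $u$ and satisfies $c\in\spn(u,u')$. For each $u'$ this has probability at most $p^{-2}$, and $|S|\le16p^2$.

\item $\E[N(\ell(v,w))\,\mathbf 1(\text{valid})]=O(1)$. By Lemma~\ref{lem:triples}, the vectors of $\Gamma$ in $\spn(v,w)$ contribute $O(1)$ on average. Any other $v'\in\Gamma$ is counted only if $c\in\spn(v,w,v')$. This has probability at most $1/p$, and $|\Gamma|\le p$.
\end{itemize}
By Markov's inequality, with probability at least $1/2$ the tuple is valid and its term in (\ref{eq:count}) is at least a positive absolute constant. So (\ref{eq:count}) has expectation $\Omega(p^{5/2})$. There are $p^2(p+1)$ pairs $(x,\ell)$ with $x\in\ell$. Hence some outcome has $\acc(f,P)=\Omega(p^{-1/2})$.

For $m>2$, compose $f$ with the projection onto the first two coordinates. A random line projects either to a uniform line, where we use the table above, or to a point, where we use the correct constant. The acceptance probability does not decrease. Fixing the last $m-2$ coordinates shows that $\agr_1$ does not increase.
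\end{proof}

\section{Conclusions}

Over prime fields, the lines test estimates the agreement of a function with degree $d$ polynomials to within $O(\sqrt{d/q})$, in any dimension, and the exponent $1/2$ is the best that holds for all $d$. The characteristic enters our proof only through the inequality $R<p$, which ensures that the roots of $H$ in $Z$ can be separated by derivatives. We close with two questions.
\begin{enumerate}
\item Theorem~\ref{thm:lower} concerns $d=1$. When $q$ is prime and $d$ is a constant fraction of $q$, can the error term be reduced to $O(d/q)$?
\item When $p$ lies between $(q/d)^{2/3}$ and $q/d$, the error term of Theorem~\ref{thm:main} is of order $p^{-1/2}$. Is this the true order?
\end{enumerate}

\begin{thebibliography}{99}

\bibitem{ALMSS} S. Arora, C. Lund, R. Motwani, M. Sudan and M. Szegedy. Proof verification and the hardness of approximation problems. \emph{J. ACM} 45, 1998.

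\bibitem{AS} S. Arora and M. Sudan. Improved low-degree testing and its applications. \emph{Combinatorica} 23, 2003.

\bibitem{DKTZ} Q. Dao, S. D. Kominers, J. Thaler and K. Z. Zheng. Cube-root soundness is optimal for the line-versus-point test. ECCC TR26-147, revision 6, November 2026.

\bibitem{DKSS} Z. Dvir, S. Kopparty, S. Saraf and M. Sudan. Extensions to the method of multiplicities, with applications to Kakeya sets and mergers. \emph{SIAM J. Comput.} 42, 2013.

\bibitem{FS} K. Friedl and M. Sudan. Some improvements to total degree tests. \emph{Proc. 3rd ISTCS}, 1995. Corrected version on arXiv, 2013.

\bibitem{GS} V. Guruswami and M. Sudan. Improved decoding of Reed--Solomon and algebraic-geometry codes. \emph{IEEE Trans. Inform. Theory} 45, 1999.

\bibitem{GK} L. Guth and N. H. Katz. On the Erd\H{o}s distinct distances problem in the plane. \emph{Ann. of Math.} 181, 2015.

\bibitem{HKSS} P. Harsha, M. Kumar, R. Saptharishi and M. Sudan. An improved line-point low-degree test. \emph{Proc. 65th FOCS}, 2024. arXiv:2311.12752.

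\bibitem{KTZ} S. D. Kominers, J. Thaler and K. Z. Zheng. Improved soundness for the line-versus-point test. ECCC TR26-147, 2026.

\bibitem{Lew} M. Lewko. A Szemer\'edi--Trotter theorem in arbitrary fields. arXiv:2609.27023, 2026.

\bibitem{PSTX} T. Pham, C.-Y. Shen, D. T. Tran and B. Xue. Distance conjectures via incidence theorems. arXiv:2610.01795, 2026.

\bibitem{PS} A. Polishchuk and D. Spielman. Nearly-linear size holographic proofs. \emph{Proc. 26th STOC}, 1994.

\bibitem{RaS} R. Raz and S. Safra. A sub-constant error-probability low-degree test, and a sub-constant error-probability PCP characterization of NP. \emph{Proc. 29th STOC}, 1997.

\bibitem{RS} R. Rubinfeld and M. Sudan. Robust characterizations of polynomials with applications to program testing. \emph{SIAM J. Comput.} 25, 1996.

\bibitem{STV} M. Sudan, L. Trevisan and S. Vadhan. Pseudorandom generators without the XOR lemma. \emph{J. Comput. System Sci.} 62, 2001.

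\end{thebibliography}

\end{document}
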